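# Strong factorization for representations of arbitrary Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, for all connected Lie groups, the Gimperlein–Krötz–Lienau conjecture on strong factorization of analytic vectors and its counterpart for smooth vectors. In a Banach representation, every smooth vector is Π(χ)w for a single test function χ of arbitrarily small support. The same holds in all Fréchet representations of a connected group G if and only if neither ℝ nor the universal cover of SL₂(ℝ) is a quotient of G. Necessity rests on a Titchmarsh convolution theorem for all connected Lie groups without compact subgroups.

## 1. Introduction

Let $G$ be a connected Lie group with a left-invariant Riemannian metric. Write $dg$ for the resulting left Haar measure and $|g|=d(e,g)$. Representations $(\pi,E)$ are continuous and act on complex Fréchet spaces. Put $\mathcal D(G)=C_c^\infty(G)$ and
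$$\Pi(\chi)v=\int_G\chi(g)\pi(g)v\,dg .$$
Dixmier and Malliavin [DM] proved that every smooth vector $v\in E^\infty$ is a finite sum of vectors $\Pi(\chi)w$ with $\chi\in\mathcal D(G)$ and $w\in E^\infty$. The *strong* factorization problem asks when one term suffices.

A representation has *exponential type* if for each continuous seminorm $p$ there are a continuous seminorm $q$ and $\lambda>0$ with $p(\pi(g)v)\le e^{\lambda|g|}q(v)$; see [CDHVZ, Lemma 2.2]. This includes Banach representations and the $F$-representations of [GKL].

Let $\mathcal R(G)$ be the space of continuous functions that are $O(e^{-\lambda|g|})$ for every $\lambda$. Let $\mathcal K(G)$ consist of the smooth functions whose left- and right-invariant derivatives of all orders lie in $\mathcal R(G)$. Let $\mathcal A(G)$ be the space of analytic vectors for $G\times G$ acting on $\mathcal R(G)$.

Fix a basis $(X_i)$ of $\mathfrak g$. We give the space $E^\omega$ of analytic vectors its usual bornology: $B\subset E^\infty$ is a *bounded subset of* $E^\omega$ if, for some $h\ge1$, the set
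$$\{\pi(X_{i_1}\cdots X_{i_k})v/(h^kk!) : v\in B,\ k\ge0,\ i_1,\dots,i_k\}\tag{1}$$
is bounded in $E$. For $B=\{v\}$ this characterizes analytic vectors.

### Previous results

* Strong factorization over $\mathcal D(G)$ holds if $\mathfrak g$ has a *toroidal basis*, that is, a basis of elements generating circle subgroups [DM, §4]. For unitary representations of simply connected nilpotent groups it holds over the Schwartz algebra [DM, §7].
* Chaves, Debrouwere, Hernández, Vindas and Zamora proved it over $\mathcal K(G)$ for exponential solvable groups. They conjectured it for all connected groups [CDHVZ, Conjecture 1.3].
* Gimperlein, Krötz and Lienau wrote each analytic vector as a sum of two terms $\Pi(\chi)w$ with $\chi\in\mathcal A(G)$, and conjectured that one suffices [GKL, Conjecture 6.4]. They proved this for Banach representations of $\mathbb R$ and announced it for $SL_2(\mathbb R)$. It is known for $\mathbb R^n$ [DPV] and for compact groups [DHV]. A version for bounded sets is [CDHVZ, Conjecture 1.4].
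* Ehrenpreis' problem asks whether every test function is a convolution of two test functions. The answer is yes for $\mathbb R$ [Y] and for groups with a toroidal basis, such as semisimple groups with finite centre [DM]. It is no for $\mathbb R^n$, $n\ge2$ [RST, DM]. These results do not cover the universal cover $\widetilde{SL}_2$ of $SL_2(\mathbb R)$.

### New results

The first theorem proves all the conjectures above.

**Theorem A.** *Let $\pi$ be a representation of exponential type of a connected Lie group $G$.*

1. *For every bounded $B\subset E^\infty$ there are $\chi\in\mathcal K(G)$ and a bounded $B'\subset E^\infty$ with $B=\Pi(\chi)B'$.*
2. *For every bounded $B\subset E^\omega$ there are $\chi\in\mathcal A(G)$ and a bounded $B'\subset E^\omega$ with $B=\Pi(\chi)B'$.*

For Banach representations, and so for unitary ones, the Dixmier–Malliavin theorem itself holds with one term.

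**Theorem B.** *Let $\pi$ be a Banach representation of any Lie group, and let $U$ be a neighbourhood of $e$. For every bounded $B\subset E^\infty$ there are $\chi\in\mathcal D(G)$ supported in $U$ and a bounded $B'\subset E^\infty$ with $B=\Pi(\chi)B'$.*

For general Fréchet representations, Dixmier and Malliavin's sufficient condition turns out to be necessary.

**Theorem C.** *For a connected Lie group $G$ the following are equivalent.*

1. *In every Fréchet representation, every smooth vector equals $\Pi(\chi)w$ for some $\chi\in\mathcal D(G)$ and $w\in E$.*
2. *The conclusion of Theorem B holds for every Fréchet representation.*
3. *$\mathfrak g$ has a toroidal basis.*
4. *Neither $\mathbb R$ nor $\widetilde{SL}_2$ is a quotient of $G$.*

**Theorem D.** *There is $f\in\mathcal D(\widetilde{SL}_2)$ such that, in every factorization $f=\mu*\nu$ into compactly supported measures, one factor is a point mass. If $G$ is connected and $\operatorname{Hom}(G,\mathbb R)=0$, for example if $G$ is semisimple, then Ehrenpreis' problem for $G$ has a positive answer exactly when $\widetilde{SL}_2$ is not a quotient of $G$.*

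When $\dim\operatorname{Hom}(G,\mathbb R)\ge2$ the answer is negative, because $\mathbb R^2$ is a quotient. We do not settle Ehrenpreis' problem for the remaining groups with $\dim\operatorname{Hom}(G,\mathbb R)=1$.

Call $G$ *compact-free* if it has no nontrivial compact subgroup. Theorems C and D depend on the following result.

**Theorem E.** *Let $\mu,\nu$ be nonzero compactly supported complex measures on a connected compact-free Lie group $G$. Then $\mu*\nu\ne0$. Moreover, for any transitive analytic action of $G$ on $\mathbb R$ and any $s\in\mathbb R$, the function $g\mapsto g\cdot s$ has the same maximum and minimum on $\operatorname{supp}(\mu*\nu)$ as on $\operatorname{supp}\mu\cdot\operatorname{supp}\nu$.*

The absence of zero divisors was known for abelian groups (Titchmarsh, Lions, Weiss [W]) and for supersolvable groups (Garncarek [Ga]). Theorem E answers the question raised in [Ga] for all connected Lie groups.

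Sections 2–4 prove Theorems A and B. They combine the canonical products of [DM] with the wave-equation calculus of [CGT], which was brought into this subject in [GKL]. The new step is to absorb the second term of a two-term factorization into the first. Sections 5–7 prove Theorems E, D and C.

## 2. Factorization for cosine families

A *cosine family* on a Fréchet space $V$ will mean continuous operators $\mathsf C(t)=\mathsf C(-t)$, $t\in\mathbb R$, together with a continuous operator $D$, such that:

* **(C1)** $t\mapsto\mathsf C(t)v$ is continuous, and for each continuous seminorm $p$ there are $q,\lambda$ with $p(\mathsf C(t)v)\le e^{\lambda|t|}q(v)$;
* **(C2)** $2\mathsf C(s)\mathsf C(t)=\mathsf C(s+t)+\mathsf C(s-t)$;
* **(C3)** $\mathsf C(t)v=v-\int_0^t(t-s)\mathsf C(s)Dv\,ds$.

Let $\mathcal U$ be the Fréchet algebra of even entire functions that decrease faster than every power of $|z|$ in each horizontal strip. The formula $f(z)=\int k_f(t)\cos(tz)\,dt$ identifies $\mathcal U$ topologically with the even functions $k_f\in\mathcal K(\mathbb R)$. Define
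$$f(\sqrt D)v=\int k_f(t)\mathsf C(t)v\,dt .$$
By (C1) this is continuous in $f$ and $v$. By (C2) it is multiplicative in $f$. For an even polynomial $P$, the symbol $P(\sqrt D)$ denotes the corresponding polynomial in $D$. Integration by parts and (C3) give $(fP)(\sqrt D)=f(\sqrt D)P(\sqrt D)$.

**Lemma 2.1.** *Let $P_n$ be even polynomials with $|P_n(z)|\le e^{c|z|}$ that converge locally uniformly to $P$. Suppose $P_n(\sqrt D)v\to u$ in $V$. If $f,\rho\in\mathcal U$ and $fP=1-\rho$, then*
$$f(\sqrt D)u=v-\rho(\sqrt D)v .$$
*In particular, if $f,r\in\mathcal U$ and $f\cdot(P+r)=1$, then*
$$v=f(\sqrt D)\bigl(u+r(\sqrt D)v\bigr).\tag{2}$$

*Proof.* Put $e_s(z)=e^{-sz^2}$ for $s>0$. Then $e_sfP_n\to e_s(1-\rho)$ in $\mathcal U$. Therefore
$$e_s(\sqrt D)\bigl(f(\sqrt D)u-v+\rho(\sqrt D)v\bigr)=0 .$$
The functions $k_{e_s}$ form a Gaussian approximate identity, so $e_s(\sqrt D)\to1$ strongly as $s\to0$, by (C1). This proves the first formula. For (2), take $\rho=fr$. ∎

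Write $\mathcal D_\delta$ for the Fréchet space of smooth functions on $\mathbb R$ supported in $[-\delta,\delta]$.

**Proposition 2.2.** *Let $B\subset V$ be bounded.*

1. *There are $f\in\mathcal U$ and a bounded $B'\subset V$ with $B=f(\sqrt D)B'$.*
2. *Let $\mathcal N$ be a neighbourhood of $0$ in $\mathcal D_\delta$. There are $f,\rho\in\mathcal U$ with $k_f\in\mathcal D_\delta$ and $k_\rho\in\mathcal N$ such that, if $1-\rho(\sqrt D)$ is an automorphism of $V$, then $B=f(\sqrt D)B'$ for a bounded $B'\subset V$.*

*Proof.* Let $p_1\le p_2\le\cdots$ define the topology of $V$. For numbers $a_j\ge2^j$ put
$$P_n(z)=\prod_{j\le n}\Bigl(1+\frac{z^2}{a_j^2}\Bigr),\qquad P=\lim P_n .$$
Then $|P_n(z)|\le e^{2|z|}$. Choose the $a_n$ successively, so large that
$$a_n^{-2}\sup_{v\in B}p_n\bigl(DP_{n-1}(\sqrt D)v\bigr)\le2^{-n}.$$
Then $P_n(\sqrt D)v$ converges, uniformly on $B$, to a bounded family $(u_v)_{v\in B}$. At each step we remain free to take $a_n$ larger.

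(1) We remove the zeros of $P$ by a perturbation in $\mathcal U$. With $\gamma_0$ denoting Euler's constant, put
$$q(w)=\exp\Bigl(-\gamma_0+\int_0^1\frac{1-e^{-sw}}s\,ds\Bigr).$$
This function is entire and has no zeros. The classical formula for the exponential integral gives, for $\operatorname{Re}w\ge1$,
$$q(w)=we^{E_1(w)},\qquad E_1(w)=\int_1^\infty e^{-sw}\frac{ds}s,\qquad |E_1(w)|\le e^{-\operatorname{Re}w}.$$
Hence $Q(z)=\prod_j a_j^{-2}q(z^2+a_j^2)$ converges to an even entire function without zeros. On the region $\operatorname{Re}z^2\ge0$ we have
$$Q(z)=P(z)e^{\beta(z)},\qquad|\beta(z)|\le e^{-\operatorname{Re}z^2}.$$
On the same region $|P(z)|\ge\prod_{j\le n}(|z|^2/a_j^2)$ for every $n$. Each horizontal strip lies in this region apart from a bounded set. It follows that $f=1/Q$ and $r=Q-P$ belong to $\mathcal U$. Now apply (2).

(2) Choose nonzero even functions $0\le\theta_j\in\mathcal D_{2^{-j}\delta}$, and put $\eta_j=\theta_j/\hat\theta_j(ia_j)$. Define $\psi_n\in\mathcal D_\delta$ by
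$$1-\hat\psi_n=\prod_{j\le n}(1-\hat\eta_j),\qquad\psi_0=0 .$$
We have $\hat\theta_n(ia)=\int\theta_n(t)\cosh(at)\,dt\to\infty$ as $a\to\infty$. Thus $\psi_n-\psi_{n-1}=\eta_n-\eta_n*\psi_{n-1}$ tends to $0$ in $\mathcal D_\delta$ as $a_n\to\infty$. We can therefore arrange that $\psi_n$ converges to some $\psi\in\mathcal N$. Put $\rho=\hat\psi$.

Since $1-\hat\eta_j$ vanishes at $\pm ia_j$, the function $f_n=(1-\hat\psi_n)/P_n$ is entire of exponential type at most $\delta$. On $\mathbb R$ it is dominated by a fixed multiple of $1/P_1$. By the Paley–Wiener theorem, its inverse Fourier transform is supported in $[-\delta,\delta]$. The same then holds for the $L^1(\mathbb R)$-limit $f=(1-\rho)/P$. This limit decreases rapidly, so $k_f\in\mathcal D_\delta$.

Lemma 2.1 gives $f(\sqrt D)u_v=(1-\rho(\sqrt D))v$. The two operators commute, so we may take $B'=\{(1-\rho(\sqrt D))^{-1}u_v: v\in B\}$. ∎

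## 3. The wave equation in a representation

Let $\Delta\ge0$ be the Laplace–Beltrami operator of $G$. It is left-invariant, so it is an element of $U(\mathfrak g)$. Define distributions $W_t$ by
$$\langle W_t,u\rangle=(\cos(t\sqrt\Delta)u)(e).$$
By finite propagation speed, $W_t$ is supported in $\{|g|\le|t|\}$; see [CGT]. By left invariance, $(\cos(t\sqrt\Delta)u)(x)=\langle W_t,u(x\,\cdot)\rangle$. The spectral theorem therefore gives
$$2W_s*W_t=W_{s+t}+W_{s-t},\qquad \langle W_t,u\rangle=u(e)-\int_0^t(t-s)\langle W_s,\Delta u\rangle\,ds.\tag{3}$$
Fix an integer $m>\dim G/4$. The local Sobolev inequality and $\|\cos(t\sqrt\Delta)\|\le1$ give
$$|\langle W_t,u\rangle|\le C\|(1+\Delta)^mu\|_{L^2}\qquad(u\in\mathcal D(G)).\tag{4}$$

Let $\theta$ be a symmetric test function of integral one supported in the unit ball, and put $\zeta_R=1_{\{|g|\le R+2\}}*\theta$. This cutoff equals $1$ for $|g|\le R+1$ and vanishes for $|g|>R+3$. Each of its left-invariant derivatives is bounded independently of $R$. Volumes of balls grow at most exponentially. Applying (4) to $\zeta_{|t|}u$, we obtain for all $u\in C^\infty(G)$
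$$|\langle W_t,u\rangle|\le Ce^{c|t|}\max_{|\alpha|\le2m}\ \sup_{|g|\le|t|+3}|X^\alpha u(g)|.\tag{5}$$

Now let $\pi$ have exponential type and put $V=E^\infty$. Since $\|\operatorname{Ad}g\|$ grows at most exponentially, the representation on $V$ also has exponential type. The orbit maps $o_v(g)=\pi(g)v$ are smooth with values in $V$. Put
$$\mathsf C(t)v=\langle W_t,o_v\rangle,\qquad D=\pi(\Delta).$$
By Hahn–Banach, (5) holds for $V$-valued functions, with any continuous seminorm in place of the absolute value. Since $X^\alpha o_v=o_{\pi(X^\alpha)v}$, this gives the bound in (C1). Then (3) gives continuity in $t$, (C2) and (C3). Thus $\mathsf C$ is a cosine family.

**Lemma 3.1.** *The formula $\kappa_f=\int k_f(t)W_t\,dt$ defines a continuous map $\mathcal U\to\mathcal K(G)$, and $f(\sqrt D)=\Pi(\kappa_f)$ on $V$. If $k_f\in\mathcal D_\delta$, then $\kappa_f$ is supported in $\{|g|\le\delta\}$.*

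*Proof.* By (4), $\kappa_f$ is a distribution. By (3), $\Delta^j\kappa_f=(-1)^j\int k_f^{(2j)}(t)W_t\,dt$. Finite propagation speed and (4) bound the $H^{-2m}$ norm of $\Delta^j\kappa_f$ on the unit ball about $g$ by
$$C\int_{|t|\ge|g|-1}|k_f^{(2j)}(t)|\,dt .$$
Interior elliptic estimates on these balls are uniform in $g$, by left invariance. Hence $\kappa_f$ is smooth, and each quantity $\sup_g e^{\lambda|g|}|X^\alpha\kappa_f(g)|$ is bounded by a continuous seminorm of $f$. Right-invariant derivatives are combinations of left-invariant ones with exponentially bounded coefficients. This proves the first assertion.

By (5) and dominated convergence,
$$\Pi(\kappa_f)v=\lim_{R\to\infty}\langle\kappa_f,\zeta_Ro_v\rangle=\lim_{R\to\infty}\int k_f(t)\langle W_t,\zeta_Ro_v\rangle\,dt=f(\sqrt D)v .$$
The support statement is immediate. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A(1).** Combine Proposition 2.2(1) with Lemma 3.1. ∎

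**Proof of Theorem A(2).** The function $\kappa_f$ is the convolution kernel of $f(\sqrt\Delta)$. We use [GKL, Theorem 4.2]:

> Let $f$ be even and entire, and let $c,\vartheta>0$. If $e^{c|z|}f(z)$ is bounded on $\{|\operatorname{Im}z|<N\}\cup\{|\operatorname{Im}z|<\vartheta|\operatorname{Re}z|\}$ for every $N$, then $\kappa_f\in\mathcal A(G)$.

Let $B$ satisfy (1). The operator $\Delta$ is a linear combination of words of length one or two in the $X_i$. So there is a constant $c$, depending only on $\Delta$, such that for each continuous seminorm $p$ on $E$ and all $v\in B$,
$$p\bigl(\pi(X_{i_1}\cdots X_{i_k})D^jv\bigr)\le C_p\,c^jh^{k+2j}(k+2j)!\le C_p(2h)^kk!\,(4ch^2)^j(2j)! .$$
Fix $\varepsilon>0$ with $4ch^2\varepsilon^2<1$. Then $u_v=\sum_j\varepsilon^{2j}D^jv/(2j)!$ converges in $V$, and $\{u_v:v\in B\}$ is bounded in $E^\omega$.

We use the following functions, where $f$ is the multiplier $\alpha_\varepsilon$ of [GKL]:
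$$P(z)=\cosh\varepsilon z,\qquad f(z)=2e^{-\varepsilon z\operatorname{erf}z},\qquad r=1/f-P .$$
All three are even and entire. In the sector $|\operatorname{Im}z|\le\frac12\operatorname{Re}z$ we have $z\operatorname{erf}z=z+O(e^{-\operatorname{Re}z^2})$. The leading terms of $1/f$ and $P$ thus cancel, and both $f$ and $r$ are $O(e^{-\varepsilon\operatorname{Re}z})$ in this sector. Consequently $f,r\in\mathcal U$ and $\kappa_f,\kappa_r\in\mathcal A(G)$.

Apply (2), with $P_n$ the Taylor polynomials of $P$. It gives
$$v=\Pi(\kappa_f)\bigl(u_v+\Pi(\kappa_r)v\bigr)\qquad(v\in B).$$
Finally, $\pi(Y)\Pi(\kappa_r)=\Pi(L(Y)\kappa_r)$ for $Y\in U(\mathfrak g)$, where $L$ is the left regular representation on $\mathcal R(G)$. Since $\kappa_r$ is analytic for $L$, the set $\Pi(\kappa_r)B$ is bounded in $E^\omega$. ∎

**Proof of Theorem B.** Restricting to the identity component, we may assume $G$ is connected. Choose $\delta$ with $\{|g|\le\delta\}\subset U$. By Lemma 3.1, we can choose $\mathcal N$ in Proposition 2.2(2) so small that $K=\Pi(\kappa_\rho)$ has norm at most $\frac12$ on $E$. Then $1-K$ is invertible on $E$.

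The operator $K$ maps $E$ continuously into $E^\infty$. Hence $(1-K)^{-1}=1+K(1-K)^{-1}$ restricts to a continuous operator on $E^\infty$. So $1-\rho(\sqrt D)$ is an automorphism of $V$, and $\chi=\kappa_f$ has the required properties. ∎

## 5. A Titchmarsh theorem for Lie groups

### 5.1. A positivity lemma

Write $K\succeq0$ if the kernel $K(z,w)$ is positive semidefinite. Such kernels are closed under sums, limits and, by Schur's theorem, products. The next proof shows that high powers of certain kernels are locally positive up to an exponentially small error. For a related global phenomenon see [CD].

**Lemma 5.1.** *Let $\Phi(z,w)=\Phi(w,z)$ be real-valued and analytic near $0\in\mathbb R^d\times\mathbb R^d$. Suppose $\Phi(0,0)=0$ and the matrix $\partial_z\partial_w\Phi(0,0)$ is positive definite. Then $0\in\mathbb R^d$ has a neighbourhood $\Omega$ with the following property. If a complex measure $F$, compactly supported in $\Omega$, satisfies*
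$$\iint e^{\tau\Phi(z,w)}\,dF(z)\,\overline{dF(w)}=O(e^{-2\delta\tau})\qquad(\tau\to+\infty)$$
*for some $\delta>0$, then $0\notin\operatorname{supp}F$.*

*Proof.* Put $\ell(z)=\Phi(z,0)$. After a linear change of coordinates,
$$\Phi=\ell(z)+\ell(w)+2z\cdot w+\sum r_{\alpha\beta}z^\alpha w^\beta,$$
where the sum is over $|\alpha|,|\beta|\ge1$ with $|\alpha|+|\beta|\ge3$. By analyticity, we can fix $L\ge1$ so large that $\sum|r_{\alpha\beta}|L^{1-(|\alpha|+|\beta|)/2}\le1$. The symmetric matrix $(L^{|\alpha|-1}\delta_{\alpha\beta}+r_{\alpha\beta})_{\alpha,\beta\ne0}$ is then positive semidefinite. Since $(z\cdot w)^k\succeq\sum_{|\alpha|=k}z^\alpha w^\alpha$, we have near $0$
$$\Theta:=\sum r_{\alpha\beta}z^\alpha w^\beta+\sum_{k\ge1}L^{k-1}(z\cdot w)^k\succeq0 .$$
Moreover,
$$\Phi=\ell(z)+\ell(w)+\Theta+\varphi(z\cdot w),\qquad\varphi(s)=s-\sum_{k\ge2}L^{k-1}s^k .$$

Write $e^{\tau\varphi(s)}=\sum b_ks^k$ and put $N=\lfloor\tau/(12L)\rfloor$. Then $b_0=1$ and
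$$(k+1)b_{k+1}=\tau\Bigl(b_k-\sum_{j=1}^k(j+1)L^jb_{k-j}\Bigr).$$
We claim that $b_{k+1}\ge6Lb_k$ for $k<N$. If this holds for all smaller indices, the last sum is at most $b_k\sum_{j\ge1}3^{-j}=b_k/2$. Then $b_{k+1}\ge\tau b_k/(2k+2)\ge6Lb_k$, proving the claim. In particular $b_k\ge1$ for $k\le N$.

Cauchy's estimate on $|s|=1/(2L)$ gives $|b_k|\le e^\tau(2L)^k$ for all $k$. Choose $\Omega$ so small that, on $\Omega\times\Omega$,
$$2L|z\cdot w|\le e^{-36L},\qquad|\ell(z)+\ell(w)+\Theta(z,w)|\le1 .$$
The terms $b_k(z\cdot w)^k$ with $k>N$ then sum to at most $2e^{-2\tau}$ in absolute value. Thus, uniformly on $\Omega\times\Omega$,
$$e^{\tau\Phi}=e^{\tau\ell(z)}e^{\tau\ell(w)}K_\tau+O(e^{-\tau}),\qquad K_\tau=e^{\tau\Theta}\sum_{k\le N}b_k(z\cdot w)^k .$$
By Schur's theorem, $K_\tau\succeq z^\alpha w^\alpha$ whenever $|\alpha|\le N$. We may assume $\delta\le\frac12$. Integrating against $dF(z)\overline{dF(w)}$ gives, for every $\alpha$,
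$$\int z^\alpha e^{\tau\ell(z)}\,dF(z)=O(e^{-\delta\tau}).$$

A compactly supported measure $\sigma$ on $\mathbb R$ with $\int e^{\tau s}d\sigma(s)=O(e^{-\delta\tau})$ is supported in $(-\infty,-\delta]$. Indeed, $\int e^{\tau(s+\delta)}d\sigma(s)$ is bounded on $\operatorname{Re}\tau\ge0$ by Phragmén–Lindelöf in two quadrants, and Paley–Wiener applies.

Apply this to the push-forward of $z^\alpha F$ under $\ell$. For every $h\in C_c((-\delta,\infty))$, all moments of the measure $(h\circ\ell)F$ vanish, so this measure is zero. Thus $F=0$ on $\{\ell>-\delta\}$, which is a neighbourhood of $0$. ∎

### 5.2. Points that cannot cancel

Let $S$ be a compact subset of a Lie group. Call $g\in S$ *sharp* if:

* **(a)** $g\gamma$ and $g\gamma^{-1}$ both lie in $S$ only when $\gamma=e$;
* **(b)** there is a real analytic function $p$ near $g$ such that $p|_S$ has a strict local maximum at $g$, and $X^2p(g)>0$ for every nonzero $X\in\mathfrak g$ with $Xp(g)=0$.

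Condition (a) is Bowditch's notion of an extreme point [B]. Both conditions are invariant under left and right translations. Replacing $p$ by $e^{K(p-p(g))}-1$ with $K$ large, we may always assume that $p(g)=0$ and $X^2p(g)>0$ for all $X\neq0$.

**Proposition 5.2.** *Let $\mu,\nu$ be compactly supported complex measures on any Lie group. Every sharp point of $S=\operatorname{supp}\mu\cdot\operatorname{supp}\nu$ belongs to $\operatorname{supp}(\mu*\nu)$.*

*Proof.* A sharp point $g$ has only one representation $g=xy$ with $x\in\operatorname{supp}\mu$ and $y\in\operatorname{supp}\nu$. Indeed, if also $g=x'y'$, then $\gamma=y^{-1}y'$ satisfies $g\gamma=xy'\in S$ and $g\gamma^{-1}=x'y\in S$. Translating $\mu$ on the left and $\nu$ on the right, we may assume $x=y=g=e$.

Suppose $e\notin\operatorname{supp}(\mu*\nu)$. By uniqueness of the representation, restricting $\mu$ and $\nu$ to any neighbourhood of $e$ does not change $\mu*\nu$ near $e$. We may therefore make their supports as small as we wish, keeping $e$ in both. Then $\sigma=\mu*\nu$ is supported in $\{p\le-\delta\}$ for some $\delta>0$.

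Use exponential coordinates, and write $m(x,y)$ for the group law. For $z=(z_1,z_2)$ and $w=(w_1,w_2)$ near $0$ in $\mathfrak g\oplus\mathfrak g$, put
$$\Phi(z,w)=p(m(w_1,z_2))+p(m(z_1,w_2))-\tfrac M2\,|m(w_1,z_2)-m(z_1,w_2)|^2 .$$
The crossed grouping of the variables is modelled on the Newman–Shapiro identity in Fock space [NS]. The function $\Phi$ is symmetric. Let $b(x,y)$ be the bilinear term in the Taylor series of $p(m(x,y))$. The quadratic form of $\partial_z\partial_w\Phi(0,0)$ is
$$2b(z_1,z_2)+M|z_1-z_2|^2 .$$
Since $b(X,X)=X^2p(e)>0$ for $X\ne0$, this form is positive definite for large $M$. Fix such an $M$; it depends only on $p$.

Take the supports so small that Lemma 5.1 applies to $F=\bar\mu\otimes\nu$. Then
$$\iint e^{\tau\Phi}\,dF(z)\,\overline{dF(w)}=\iint e^{\tau\left(p(g)+p(g')-\frac M2|g-g'|^2\right)}\,d\sigma(g)\,\overline{d\sigma(g')}=O(e^{-2\delta\tau}).$$
The lemma gives $0\notin\operatorname{supp}F$, a contradiction. ∎

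### 5.3. Existence of sharp points

We first record a standard structural fact.

**Lemma 5.3.** *If $G$ is connected and $\mathfrak g$ has no toroidal basis, then $\mathbb R$ or $\widetilde{SL}_2$ is a quotient of $G$.*

*Proof.* The span $\mathfrak n$ of $\{X:\exp X=e\}$ is $\operatorname{Ad}$-invariant, so it is a proper ideal. It contains the Lie algebra of every torus, and hence that of every compact subgroup. Choose a quotient $\mathfrak s$ of $\mathfrak g/\mathfrak n$ that is one-dimensional or simple.

Every real simple Lie algebra other than $\mathfrak{sl}_2(\mathbb R)$ contains $\mathfrak{su}(2)$. A copy of $\mathfrak{su}(2)$ in $\mathfrak s$ would lift to $\mathfrak g$ by Levi's theorem. The lift would generate a compact subgroup and so lie in $\mathfrak n$, which is impossible. Thus $\mathfrak s$ is $\mathbb R$ or $\mathfrak{sl}_2(\mathbb R)$.

The universal cover of $G$ maps onto the simply connected group of $\mathfrak s$. This map kills $\pi_1(G)$, since every loop in $G$ is homotopic to one in a maximal compact subgroup. So it descends to $G$. ∎

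The group $\widetilde{SL}_2$ acts transitively on the universal cover $\mathbb R$ of the projective line. By Lemma 5.3, every nontrivial connected compact-free Lie group therefore has a transitive analytic action on $\mathbb R$. By connectedness, any such action is by increasing maps.

**Lemma 5.4.** *Let $S$ be a nonempty compact subset of a connected compact-free Lie group $G$. Then $S$ has a sharp point. For any transitive analytic action on $\mathbb R$, the function $t(g)=g\cdot0$ attains its maximum over $S$ at a limit of sharp points.*

*Proof.* We use induction on $\dim G$, the trivial group being clear. For nontrivial $G$ it suffices to prove the second statement.

The stabilizer $H$ of $0$ is compact-free of codimension one. It is connected because $G/H\cong\mathbb R$. The maximizers of $t$ on $S$ form the intersection of $S$ with a left coset of $H$. By induction and a left translation, we may assume that $t\le0$ on $S$ and that $e$ is a sharp point of $S\cap H$ in $H$. We show that $e$ is a limit of sharp points of $S$.

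First, $e$ satisfies (a) in $S$. If $\gamma^{\pm1}\in S$, then $\gamma^{\pm1}\cdot0\le0$. Monotonicity forces $\gamma\in H$, so $\gamma=e$.

Take the normalized function $p$ for $S\cap H$, extend it analytically to a neighbourhood of $e$ in $G$, and add a large multiple of $t^2$. On a small compact neighbourhood $U$ of $e$ we then have $X^2p\ge c|X|^2$ with $c>0$. Also $p<0$ on $(S\cap H\cap U)\setminus\{e\}$.

The curve $s\mapsto t(g\exp sX)$ solves an equation $\dot y=a(y)$, where $a$ is the vector field on $\mathbb R$ induced by $\operatorname{Ad}(g)X$. Hence $\ddot y=a'(y)\dot y$, and so
$$|X^2t|\le C|X|\,|Xt|\quad\text{on }U.$$
Replace $p$ by $e^{Kp}-1$ with $4cK>C^2$. Then $X^2p>C|X|\,|Xp|$ on $U$ for $X\ne0$. For every $n\in\mathbb N$, the function $p_n=p+nt$ therefore satisfies
$$X\ne0,\quad Xp_n(g)=0\quad\Longrightarrow\quad X^2p_n(g)>0\qquad(g\in U).\tag{6}$$

Let $g_n$ maximize $p_n$ on $S\cap U$. From $p_n(g_n)\ge0$ and $t\le0$ we get $p(g_n)\ge0$ and $t(g_n)\to0$. Thus $g_n\to e$. For large $n$, condition (b) holds at $g_n$ with the function $p_n(g)-|\log(g_n^{-1}g)|^4$.

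Suppose (a) fails for infinitely many $n$, say $g_n\gamma_n^{\pm1}\in S$ with $\gamma_n\ne e$. Since $S$ is compact and $e$ satisfies (a), we have $\gamma_n=\exp Y_n$ for large $n$, with $0\ne Y_n\to0$. The function $s\mapsto p_n(g_n\exp sY_n)$ is then at least as large at $0$ as at $\pm1$. So it has an interior maximum on $[-1,1]$, contradicting (6). Hence $g_n$ is sharp for all large $n$. ∎

**Proof of Theorem E.** The set $\operatorname{supp}(\mu*\nu)$ is a closed subset of $S=\operatorname{supp}\mu\cdot\operatorname{supp}\nu$. By Proposition 5.2 it contains all sharp points of $S$. Apply Lemma 5.4, translating or reflecting the coordinate on $\mathbb R$ as needed. ∎

## 6. An indecomposable test function on $\widetilde{SL}_2$

We prove the first assertion of Theorem D. Put
$$e_0=0,\qquad e_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad e_3=e_1e_2 .$$
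Then $e_ie_j=\pm e_k$ whenever $\{i,j,k\}=\{1,2,3\}$.

Identify a small neighbourhood $U$ of the identity in $SL_2(\mathbb R)$ with its lift to $\widetilde{SL}_2$. On $U$ use the chart $\xi(g)=2g/\operatorname{tr}g-1\in\mathfrak{sl}_2(\mathbb R)$. Since $\exp sX\in\operatorname{span}(1,X)$, the curves $s\mapsto g\exp sX$ are straight lines in this chart.

Let $v_i\in SL_2(\mathbb R)$ be the positive multiple of $1+\varepsilon e_i$, for $0\le i\le3$. Let $\mathcal C\subset M_2(\mathbb R)$ be the convex cone they generate, and put $T=\mathcal C\cap SL_2(\mathbb R)$. Thus $\xi(T)$ is the tetrahedron with vertices $\varepsilon e_i$. Choose a test function $f$ whose support is exactly $T$.

We show that $f$ has the required property if $\varepsilon>0$ is small enough. Suppose $f=\mu*\nu$ with compact supports $S_1,S_2$, and put $S=S_1S_2\supset T$.

**Step 1: $S\subset U$.** Apply Theorem E to the action on the universal cover of the projective line. Every $g\in S$ satisfies
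$$\sup_s|g\cdot s-s|\le\sup_{g'\in T}\sup_s|g'\cdot s-s| .$$
The right side tends to $0$ with $\varepsilon$. A Möbius map depends continuously on the images of three points, so the image of $g$ in $PSL_2(\mathbb R)$ is close to the identity. The centre of $\widetilde{SL}_2$ acts as the discrete group of deck translations. So $g$ itself is close to the identity.

**Step 2: $S=T$.** Otherwise some closed Euclidean ball contains $\xi(T)$ but not $\xi(S)$. Take $g\in S$ with $\xi(g)$ farthest from its centre $\xi_0$. Then $g\notin T$. After moving $\xi_0$ directly away from $\xi(g)$, this is the unique farthest point.

The function $p=|\xi-\xi_0|^2$ satisfies (b), because the curves $g\exp sX$ are straight lines. If $g\gamma^{\pm1}\in S$, the matrix identity
$$g\gamma+g\gamma^{-1}=(\operatorname{tr}\gamma)\,g$$
exhibits $\xi(g)$ as a convex combination of $\xi(g\gamma^{\pm1})$ with positive weights. This forces $\gamma=e$. So $g$ is sharp, and Proposition 5.2 gives $g\in T$, a contradiction.

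**Step 3: mixed products lie on the edges.** Write $v_i=a_ib_i$ with $a_i\in S_1$ and $b_i\in S_2$. Since $v_0=1$, replacing $S_1,S_2$ by $S_1a_0^{-1},a_0S_2$ lets us assume $a_0=b_0=1$. Then $S_1,S_2\subset T$, and we may compute with matrices. We claim that
$$a_ib_j\in\Lambda:=\operatorname{span}(v_i,v_j)\qquad(i\ne j).\tag{7}$$

Put $\gamma=a_ia_j^{-1}$ and $h=v_j^{-1}v_i$. By Cayley–Hamilton, $\Lambda h=\Lambda$, so $h$ acts on the right on $M_2(\mathbb R)/\Lambda$. Modulo $\Lambda$,
$$a_jb_i=\gamma^{-1}v_i\equiv-\gamma v_i=-(a_ib_j)h .$$
Let $y$ be the class of $a_ib_j$. Then both $y$ and $-yh$ lie in the image of $\mathcal C$. That image is the sector spanned by the two classes $e_k-e_j$ with $k\ne i,j$.

As $\varepsilon\to0$, we have $h\to1$ and $\Lambda\to\operatorname{span}(1,e_i-e_j)$. Modulo this limiting plane the two classes are still independent. So the angle of the sector stays bounded away from $\pi$. For small $\varepsilon$ this forces $y=0$, which proves (7).

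**Step 4: one factor is trivial.** Taking one index equal to $0$ in (7) gives
$$a_i=s_i+t_ie_i,\qquad b_i=s_i'+t_i'e_i\qquad(i=1,2,3)$$
with real coefficients. For $\{i,j,k\}=\{1,2,3\}$, the $e_k$-component of $a_ib_j$ is $\pm t_it_j'$. By (7), $t_it_j'=0$. Also $(t_i,t_i')\ne(0,0)$, because $a_ib_i=v_i$.

If, say, $t_1\ne0$, then $t_2'=t_3'=0$, so $t_2\ne0$, so $t_1'=0$. Hence either all $t_i$ vanish or all $t_i'$ vanish.

In the first case $a_i=1$ and $v_i\in S_2$ for all $i$. Every $a\in S_1$ then maps each $v_i$ into $T$, so $aT\subset T$. Thus $a^n\in T$ for all $n\ge0$. The closure of these powers is a compact subsemigroup of $\widetilde{SL}_2$, hence a compact subgroup, hence trivial. So $S_1$ is a point. In the second case the same argument shows that $S_2$ is a point. ∎

## 7. The classification

**Proof of Theorem C.** The implication (2)⇒(1) is trivial, and (4)⇒(3) is Lemma 5.3.

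*(3)⇒(2).* This is essentially in [DM, §4]; we include a short proof. Let $X$ generate a circle subgroup. On $V=E^\infty$ consider the cosine family
$$\mathsf C(t)=\tfrac12\bigl(\pi(\exp tX)+\pi(\exp(-tX))\bigr),\qquad D=-\pi(X)^2 .$$
The topology of $V$ is defined by seminorms invariant under the circle. So $1-\rho(\sqrt D)$ is invertible by a Neumann series whenever $\|k_\rho\|_{L^1}\le\frac12$. Proposition 2.2(2) gives $k\in\mathcal D_\delta$ and a bounded set $B_1$ with
$$B=\Bigl(\int k(t)\pi(\exp tX)\,dt\Bigr)B_1 .$$
Repeat this along a toroidal basis $X_1,\dots,X_n$, obtaining $k_1,\dots,k_n$. Push the measure $\prod k_i(t_i)\,dt_i$ forward under $(t_i)\mapsto\exp(t_1X_1)\cdots\exp(t_nX_n)$. For small $\delta$ the result is $\chi\,dg$, with $\chi\in\mathcal D(G)$ supported in $U$. This proves (2).

*(1)⇒(4).* Property (1) passes to quotients: pull back the representation and push forward $\chi\,dg$. It suffices to show that it fails for $\mathbb R$ and for $\widetilde{SL}_2$.

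For $\mathbb R$, take translations on $E=\mathcal K(\mathbb R)$ and $v=e^{-x^2}$. The entire function $\hat v$ has no zeros. By Hadamard's theorem, $\hat\chi$ has a zero for every $\chi\in\mathcal D(\mathbb R)$. So $v\ne\chi*w$ for all $w\in E$.

For $G=\widetilde{SL}_2$, take $f$ from Section 6. We claim that for each $n$ there is $\varepsilon_n>0$ such that the conditions
$$f=\chi*w,\qquad\operatorname{supp}\chi\subset\{|g|\le n\},\qquad\|\chi\|_{C^1}\le n,\qquad\|w\|_{L^2}\le n$$
imply $\int_{|g|\ge n}|w|^2\,dg\ge\varepsilon_n$. Otherwise there is a sequence of such factorizations along which these integrals tend to $0$. Pass to a subsequence along which $\chi$ converges uniformly and $w$ converges weakly in $L^2$. The limit factors $f$ into two compactly supported functions, contrary to Section 6.

Choose a continuous increasing function $\omega\ge1$ with $\omega(n)\ge1/\varepsilon_n$, and put
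$$E=\Bigl\{w\in L^2(G):\ \|w\|_k^2=\int|w(g)|^2\,\omega(|g|+k)\,dg<\infty\ \text{ for all }k\in\mathbb N\Bigr\}.$$
This is a Fréchet space in which $\mathcal D(G)$ is dense. Left translation satisfies $\|L(x)w\|_k\le\|w\|_{k+j}$ for $|x|\le j$. It therefore defines a continuous representation, and $f$ is a smooth vector.

If $f=\chi*w$ with $\chi\in\mathcal D(G)$ and $w\in E$, then
$$\int_{|g|\ge n}|w|^2\,\omega(|g|)\,dg\ge\omega(n)\varepsilon_n\ge1$$
for all large $n$. This contradicts $\|w\|_0<\infty$. ∎

**End of the proof of Theorem D.** Push-forward to a quotient group is a surjective homomorphism of test function algebras. By Section 6, Ehrenpreis' problem therefore has a negative answer for every group with quotient $\widetilde{SL}_2$.

Suppose there is no such quotient and $\operatorname{Hom}(G,\mathbb R)=0$. By Lemma 5.3 there is a toroidal basis, generating circles $K_1,\dots,K_n$. Apply the proof of (3)⇒(2) to $v\in\mathcal D(G)$ in the left regular representation on $C^\infty(G)$. The operators used at the $i$-th step preserve the functions supported in any closed left $K_i$-invariant set. Hence $v=\chi*w$, where $w$ is smooth and supported in the compact set $K_n\cdots K_1\operatorname{supp}v$. ∎
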